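\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumptions}[theorem]{Global Assumptions}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\lv}{\underline v}
\newcommand{\uv}{\overline v}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[1]{\par\medskip\noindent\emph{#1.}\ }

\begin{document}

\title[Polynuclear growth and the stochastic FitzHugh-Nagumo equations]{Polynuclear growth as the long-time limit of the stochastic FitzHugh-Nagumo equations}
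\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the long-time behavior of the FitzHugh-Nagumo equations on the line under additive space-time white noise. The noise strength $\sigma$ and the recovery rate $\eps$ tend to zero, neither being exponentially small in terms of the other; every power law $\eps=\sigma^r$, $r>0$, is allowed. On a space-time scale $L=\exp((E+o(1))/\sigma^2)$, where $E$ is the energy of the critical Nagumo nucleus, the solution converges to the polynuclear growth model. Pairs of pulses appear at the points of a Poisson process, travel at constant speed, and annihilate when they meet. No pulse fails or splits in any other way. It follows that the lifetime of the fast pulse is asymptotically Rayleigh distributed, and that spike counts have Tracy-Widom fluctuations in an iterated limit. The system has no comparison principle and no gradient structure. The proof combines Gaussian isoperimetry, a Liouville theorem for the slow-recovery limit under forcing of finite action, and an anti-concentration estimate at the nucleus.
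\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The stochastic FitzHugh-Nagumo equations}
This paper concerns the system
\begin{subequations}\label{fhn}
\begin{align}
\partial_t u&=\partial_x^2u+f(u)-v+\sigma\xi,\label{fhn1}\\
\partial_t v&=\eps(u-\gamma v),\label{fhn2}
\end{align}
\end{subequations}
for $t>0$ and $x\in\R$, with $f(u)=u(1-u)(u-a)$ and a space-time white noise $\xi$. It describes the potential $u$ and a slow gating variable $v$ along a nerve fiber. For $\sigma=0$ and small $\eps$, both the rest state and a fast traveling pulse are stable \cite{Jones}. Eichinger, Gnann and Kuehn \cite{EGK} expanded the solution around this pulse for trace-class noise on bounded time intervals. Among the problems they left open are translation-invariant noise, the true time of breakdown, and the role of propagation failure and pulse splitting.

For white noise on the line these problems are not local. The rest state is excited somewhere at every moment, and a pulse sooner or later meets the waves so produced. One therefore has to describe the whole medium. We prove that it behaves like the \emph{polynuclear growth} (PNG) model, an exactly solvable member of the Kardar-Parisi-Zhang class. This identifies the mechanism, the time scale and the law of the death of a pulse.

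\subsection{Traveling pulses under noise}
The approach of \cite{EGK} builds on \cite{KS}. Orbital stability of stochastic waves is now known for times $\exp(\kappa/\sigma^2)$ with some $\kappa>0$, see Hamster and Hupkes \cite{HH}, MacLaurin \cite{Mac} and van Winden \cite{vW}. Kuehn and van Winden \cite{KvW} proved synchronization of pulses on such scales. These results hold while the solution stays close to one wave, so they do not see the creation or collision of pulses.

The picture we establish comes from physics. Bennett, B\"uttiker, Landauer and Thomas \cite{BBLT} modeled the driven sine-Gordon chain by a gas of kinks that are born in pairs and annihilate. This gas is the PNG model \cite{FP}, and Krug and Spohn \cite{KrS} related the chain to surface growth. For FitzHugh-Nagumo systems, optimal nucleation paths were computed numerically in \cite{HL,BG}. The description of pulses by sharp fronts and backs is classical \cite{TK}. Convergence to an interface problem is proved in \cite{AHM} as long as the interface stays smooth, and the one-dimensional interface problem, including annihilation, is analyzed in \cite{CNW}. We know of no earlier derivation of PNG from \eqref{fhn}.

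\subsection{An approach that does not linearize around the pulse}
Nucleation has probability $e^{-2E/\sigma^2}$ per unit area on the logarithmic scale, so a pulse travels a distance of about $e^{E/\sigma^2}$. Three difficulties arise.

First, on its way the pulse meets fluctuations of order one. By Borell's inequality \cite{Borell} we write the noise in each window as a uniformly small part plus a control of bounded $L^2$-norm. We then build barriers, in the spirit of Fife and McLeod \cite{FM}, that absorb every control below the nucleation threshold.

Second, errors must not accumulate over exponentially many pulse lengths. We show that an ancient solution of the limit $\eps\to0$ that stays near a pulse is exactly a pulse. The key point is that a disturbance which does not reach the other stable branch spreads strictly more slowly than a front. The use of half-relaxed limits and of the two phases as open sets follows Barles and Souganidis \cite{BS}.

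Third, the solution could stay near the critical nucleus until $v$ has changed by order one. This is invisible to large deviation estimates such as \cite{FJ}. We exclude it by varying a single Gaussian coordinate of the noise, which quantifies the sharpness of the threshold known for scalar equations \cite{DM}. Defining nucleation through restricted dynamics in boxes is an idea from lattice metastability \cite{DS}.

\subsection{Outline}
Section~\ref{sec:setting} fixes the setting and states the auxiliary results, which are proved in Appendix~\ref{sec:app}. The main results are stated in \S\ref{sec:main} and proved in \S\ref{sec:proofs}. Their limitations are discussed in \S\ref{sec:outlook}.

\section{Setting and auxiliary results}\label{sec:setting}

\subsection{Existence and uniqueness of solutions}
\begin{assumptions}
We have $0<a<\frac12$ and $0<\gamma<4/(1-a)^2$. The parameter $\eps=\eps(\sigma)\in(0,1)$ satisfies
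\begin{equation}\label{regime}
(\eps+\sigma^2)\log\frac1{\eps\sigma}\to0\qquad\text{as }\sigma\to0 .
\end{equation}
The initial state is either the rest state $(0,0)$ or the fast pulse, moving to the right with its front at $x=0$. We extend the solution to $t<0$ by this deterministic solution.
\end{assumptions}

The bound on $\gamma$ says that the rest state is the only equilibrium. We write $C$ and $\kappa$ for large and small positive constants that do not depend on $\sigma$ or $\eps$.

Let $u_L<u_R$ be the critical points of $f$, and put $v_-=f(u_L)$, $v_+=f(u_R)$ and $v_b=v_-+v_+>0$. For $v\in[v_-,v_+]$ the roots of $f=v$ are $h_-(v)\le h_0(v)\le h_+(v)$. The branches $h_-$ and $h_+$ extend to $v>v_+$ and $v<v_-$, respectively. For constant $v$, the state $h_+$ invades $h_-$ with the signed speed
\[
c(v)=\big(h_-(v)+h_+(v)-2h_0(v)\big)/\sqrt2 .
\]
This function is strictly decreasing, $|c|<1$, and $c(v_b-v)=-c(v)$. We put $c_0=c(0)=(1-2a)/\sqrt2$. The reflection $(u,v)\mapsto(u_L+u_R-u,\,v_b-v)$ preserves the deterministic part of \eqref{fhn1} and exchanges $h_-$ and $h_+$. Statements about \eqref{fhn1} therefore have \emph{mirror images}, which we use freely.

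About the fast pulse we need only the classical existence result \cite{Hastings,JKL,KSS}. As $\eps\to0$, its speed tends to $c_0$. Its orbit tends to the loop formed by the Nagumo fronts at $v=0$ and $v=v_b$ and the connecting arcs of $h_\pm$.

Let $\cG=(\partial_t-\partial_x^2+1)^{-1}$, so that $\|\cG g\|_\infty\le C\|g\|_{L^2(\R^2)}$. Put $Z=\cG(\sigma\one_{t>0}\xi)$. A solution of \eqref{fhn} is a continuous pair $(u,v)$, growing at most polynomially in $x$ on bounded time intervals, such that \eqref{fhn2} holds and $w=u-Z$ solves $\partial_tw=\partial_x^2w+f(w+Z)+Z-v$. For a rectangle $Q$ we put $Z^Q=\cG(\sigma\one_Q\xi)$.

\begin{proposition}\label{prop:exist}
There is a unique solution, and the same holds with $Z^Q$ in place of $Z$. In the latter case $|u|$ and $|v|$ are bounded in terms of $\|Z^Q\|_\infty$.

Let $L\to\infty$ with $\sigma^2\log L$ bounded. Let $\cD\subset\{t\ge0\}$ be a rectangle with lower side on $\{t=0\}$ and within $o(L)$ of $[0,\Lambda L]\times[-\Lambda L,\Lambda L]$. Let $(u^\cD,v^\cD)$ be the solution with noise $\one_\cD\xi$. With probability tending to one, $\|Z^\cD\|_\infty\le C$ and $v-v^\cD=o(1)$ uniformly for $t,|x|\le\kappa\Lambda L$. Here $\kappa$ is independent of $\Lambda$.
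\end{proposition}

The next estimate uses the skew-symmetric coupling in \eqref{fhn}.

\begin{lemma}[damping]\label{lem:damp}
Fix $b_0,b_1>0$ and let $\eps$ be small. Let $w,q$ be bounded by $M$ and solve
\[
\partial_tw=\partial_x^2w+bw-q+r_1,\qquad \partial_tq=\eps(w-\gamma q+r_2)\qquad\text{for }|x-x_0|\le R,
\]
where $R\ge2$. Suppose that $b\le b_1$, and that $b\le-b_0$ at all times outside a set $\cB$. There is a weight $0\le\rho\le e^{-\kappa|x-x_0|}$, supported in this interval and bounded below for $|x-x_0|\le1$, such that $G=\int\rho\,(w^2+q^2/\eps)\,dx+\kappa\, q(t,x_0)^2/\eps$ satisfies
\[
G'\le-\eps\gamma G+C\one_\cB\int\rho w^2+C\int\rho r_1^2+C\|r_2\|_\infty^2+CM^2e^{-\kappa R}.
\]
\end{lemma}

We apply it to solutions, with $b=f(w)/w$, and to differences of solutions, with $b$ a difference quotient of $f$. The term $\int\rho w^2$ is bounded by $CM^2$ in the first case and by $G$ in the second.

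\subsection{The scalar equation with a control}
For $\mu\in(v_-,v_+]$ write
\[
F_\mu(y)=f(h_-(\mu)+y)-\mu=y(k-y)(y-k_0),\qquad W_\mu(y)=-\int_0^yF_\mu ,
\]
where $0<k_0\le k$ and $c(\mu)=(k-2k_0)/\sqrt2$. Let $\beta_\mu$ be the first positive zero of $W_\mu$ and put $E_\mu=2\int_0^{\beta_\mu}\sqrt{2W_\mu}$. For $\mu>v_b/2$ there is no such zero, and $\beta_\mu=E_\mu=\infty$. At $\mu=0$ we drop the index:
\begin{equation}\label{defE}
E=2\int_0^\beta y\sqrt{a-\tfrac23(1+a)y+\tfrac12y^2}\,dy,\qquad \beta=\tfrac13\Big(2(1+a)-\sqrt{4(1+a)^2-18a}\Big).
\end{equation}
We fix $\eta_1>0$ such that $4E_\mu>3E$ and $h_-(\mu)<u_L/8$ for $|\mu|\le\eta_1$.

Given $g\in L^2(\R^2)$, let $y$ solve
\begin{equation}\label{yeq}
\partial_ty=N(y)+g,\qquad N(y)=\partial_x^2y+F_\mu(y),
\end{equation}
from zero initial data. Put $\cE(y)=\int(\frac12(\partial_xy)^2+W_\mu(y))\,dx$.

\begin{lemma}\label{lem:y}
Suppose that $\|g\|^2_{L^2}\le I$.
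\begin{enumerate}[(a)]
\item We have $\frac d{dt}\cE(y)=\frac14\|g\|_2^2-\|N(y)+\frac12g\|_2^2$. If $I<4E_\mu<\infty$, then $y\le\beta_\mu-\delta$ for some $\delta=\delta(I)>0$.
\item As long as $y\le\beta_\mu-\delta$, we have $\|y\|_\infty\le C$ and $\int\|y(t)\|_\infty^4dt\le C\|g\|_{L^2}^2$, with $C=C(\delta,I,\mu)$.
\end{enumerate}
\end{lemma}

\begin{lemma}[barriers]\label{lem:bar}
Fix $\mu$, $I<4E_\mu$, $M$, $\vartheta>0$ and $s\in\R$. On $\Delta=\{0\le t\le t_1,\ |x|\le x_1-st\}$ let $|w|\le M$ and
\[
\partial_tw\le\partial_x^2w+f(w)-\mu+g+\delta,\qquad w(0,\cdot)\le h_-(\mu)+\delta,\qquad \|g\|^2_{L^2(\Delta)}\le I.
\]
Let $y$ solve \eqref{yeq} with control $\one_\Delta g$.
\begin{enumerate}[(a)]
\item If $s>c(\mu)$, there are $\delta,R>0$, independent of $t_1$ and $x_1$, such that
\[
w\le h_-(\mu)+y+\vartheta\qquad\text{for }|x|\le x_1-st-R,
\]
provided that $x_1-st\ge R$ on $[0,t_1]$. For fixed $s>c(3v_b/4)$ the constants are uniform in $\mu\in[3v_b/4,v_+]$.
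\item For every small $\theta>0$ there is $\lambda_\theta>0$, independent of $\mu\in(v_-,v_b/4]$, with the following property. If $w(t,\cdot)\le h_+(\mu)-\theta$ outside a set of times of measure at most $K$, then the conclusion of (a) holds for all $s\ge c(\mu)-\lambda_\theta$. The constants $\delta,R$ then also depend on $\theta$ and $K$.
\end{enumerate}
\end{lemma}

The \emph{critical nucleus} $\phi$ is the even, positive, decaying solution of $\phi''+f(\phi)=0$. It has $\phi(0)=\beta$ and $\cE(\phi)=E$. We say that $w$ \emph{$\vartheta$-lingers} on a time interval if $\|w(t)-\phi(\cdot-x(t))\|_\infty\le\vartheta$ there, for some $\vartheta$-Lipschitz path $x(t)$.

\begin{lemma}[leaving the nucleus]\label{lem:exit}
Fix $\vartheta>0$. Let $w_n$ be bounded solutions of $\partial_tw_n=\partial_x^2w_n+f(w_n)+r_n$, with $r_n\to0$ and $w_n(0)\to\phi$ uniformly. For large $n$ there is $t_e\in[0,\infty]$ such that $w_n$ $\vartheta$-lingers on $[0,t_e]$ with $x(0)=0$. If $t_e<\infty$, one of the following holds.
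\begin{itemize}
\item[(up)] For all $R,\delta>0$ there is $C$ such that, for large $n$, $w_n(t_e+C,x)\ge1-\delta$ for $|x-x(t_e)|\le R$.
\item[(down)] $w_n(t)\le\phi(\cdot-x(t_e))+\vartheta$ for $t\ge t_e$, and $w_n\le u_L/4$ for $t\ge t_e+C$.
\end{itemize}
If $r_n\to0$ only on a time interval, the statements hold on that interval.
\end{lemma}

\begin{lemma}[separation]\label{lem:sep}
There are $\lambda_1>0$ and $\vartheta_1\in(0,(1-\beta)/4)$ such that the following holds for small $\eps$ and $d>0$. Let $(u,v)$ and $(u',v')$ be bounded solutions of \eqref{fhn} that agree up to time $t_0$, the forcing of $u'$ being that of $u$ plus $d\one_e$, where $e=[t_0,t_0+1]\times[x_0,x_0+1]$. Suppose that on $[t_0,t_0+\tau]$, $\tau\ge1$,
\begin{enumerate}[(i)]
\item $u$ $\vartheta_1$-lingers with $x(t_0)\in[x_0,x_0+1]$, and
\item each $u'(t)$ lies below some translate of $\phi+\vartheta_1$.
\end{enumerate}
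Then $d\le Ce^{-\lambda_1\tau}$.
\end{lemma}

\subsection{The limit of slow recovery}\label{sec:slow}
We call $(S,X)=(\eps t,\eps x)$ the slow variables and $(t,x)$ the fast ones. Let $V_+'=h_+(V_+)-\gamma V_+$ with $V_+(0)=0$. This function increases and reaches $v_b$ and $v_+$ at finite times $S_b<S_+$. Let $D(r)$ solve
\begin{equation}\label{Deq}
D'=\frac1{|c(V_+(D))|}-\frac1{c_0},\qquad D(0)=S_+ .
\end{equation}
The right-hand side is strictly decreasing in $D$ and vanishes at $S_b$. So $D$ is unique and decreases to $S_b$.

A \emph{pattern} consists of a front $S=T(X)$ and a back $S=B(X)$. Up to translation there are four types:
\[
\begin{array}{lll}
\text{rest:}&T=\infty,&B=\infty;\\
\text{pulse:}&T=\pm X/c_0,&B=T+S_b;\\
\text{collision:}&T=-|X|/c_0,&B=T+S_b;\\
\text{birth:}&T=|X|/c_0,&B=T+D(|X|).
\end{array}
\]
The associated profile $V$ vanishes for $S\le T$. It solves $\partial_SV=h_+(V)-\gamma V$ for $T<S<B$ and $\partial_SV=h_-(V)-\gamma V$ for $S>B$. An \emph{$\eta$-drifting pattern} is defined like a rest, pulse or collision pattern, except that the slope of $T$ may vary within $\eta/c_0$ of $\pm1/c_0$.

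Consider $\eps_n\to0$ and uniformly bounded pairs $(u_n,v_n)$ that solve \eqref{fhn2}. The sequence has \emph{action at most $I$} on a region of the slow plane if, near each compact subset, $u_n=w_n+o(1)$ with
\begin{equation}\label{weq}
\partial_tw_n=\partial_x^2w_n+f(w_n)-v_n+g_n+o(1),\qquad\limsup\|g_n\|^2_{L^2(dt\,dx)}\le I,
\end{equation}
where both $o(1)$ terms are uniform.

The \emph{limit} of the sequence consists of four objects. The functions $\lv\le\uv$ are the lower and upper limits of $v_n(z_n)$ over all sequences $z_n\to z$ in the slow plane. They are lower and upper semicontinuous, and Lipschitz in $S$. The \emph{low set} $\Omega_-$ is the union of the open rectangles $J_1\times J_2$ for which
\[
\big|\{S\in J_1:\ \sup\nolimits_{X\in J_2}u_n>u_L\}\big|\to0 .
\]
The \emph{high set} $\Omega_+$ is its mirror image. We always pass to a subsequence along which these measures converge for all rational rectangles. Further extraction then leaves $\Omega_\pm$ unchanged.

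The limit is \emph{$\eta$-close} to a pattern on a region if, within that region,
\[
\{S<T-\eta\}\cup\{S>B+\eta\}\subset\Omega_-,\quad\{T+\eta<S<B-\eta\}\subset\Omega_+,\quad|\lv-V|,\,|\uv-V|\le\eta .
\]
It \emph{equals} the pattern if this holds with $\eta=0$.

\begin{proposition}[rigidity]\label{prop:rigid}
There is $\eta_*>0$ such that the following holds.
\begin{enumerate}[(a)]
\item Let the action be at most $3E$ on $\R^2$. If the limit is $\eta_*$-close to an $\eta_*$-drifting pattern on some half-plane $\{S<S_0\}$, then it equals a pattern of the same type on $\R^2$.
\item Let the action be zero on $\{S\ge0\}$, let $\lv=\uv=0$ on $\{S\le0\}$, and let $\{S\le0\}\setminus\{0\}\subset\Omega_-$. If $0\in\Omega_-$, the limit is the rest pattern. If $0\in\cl\Omega_+$, it is the birth pattern.
\item In both cases let $K\subset\Omega_-$ be compact, with $K\subset\{S>0\}$ in case (b). The fast times at which $u_n>u_L$ somewhere in $K$ have bounded measure, and likewise for $\Omega_+$. If the limit in (a) is the rest pattern, then for large $n$ the fast times at which $u_n>u_L/2$ somewhere in $[0,1]^2$ have measure at most $C\|g_n\|^2_{L^2([-5,5]^2)}$. Both squares refer to slow variables.
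\end{enumerate}
\end{proposition}

\section{Main results}\label{sec:main}

\subsection{Convergence to polynuclear growth}
Take a Poisson process of intensity $2$ on $(0,\infty)\times\R$. From each point draw two lines forward in time, with velocities $\pm1$. If the initial state is the pulse, add a line of velocity $1$ from the origin. Stop any two lines when they meet. The resulting closed set $\mathcal X$ is the \emph{PNG diagram}. Let $\mathfrak n(t,x)$ be the number of lines that meet $(0,t]\times\{x\}$. Without the extra line this is the height of flat PNG.

For \eqref{fhn}, the \emph{spike count} $n_\sigma(t,x)$ is the number of upcrossings of $[v_b/3,2v_b/3]$ by $v(\cdot,x)$ during $[0,t]$.

\begin{theorem}\label{th:main}
There is a scale $L=L(\sigma,\eps)$, the same for both initial states, with
\[
\sigma^2\log L\to E,
\]
where $E$ is given by \eqref{defE}, such that the following holds as $\sigma\to0$.
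\begin{enumerate}[(a)]
\item The excited set $\{(t,x):t\ge0,\ v(Lt,c_0Lx)\ge v_b/2\}$ converges in law to $\mathcal X$ in the Fell topology.
\item The field $n_\sigma(Lt,c_0Lx)$ converges to $\mathfrak n(t,x)$ in finite-dimensional distributions. If the initial state is the pulse, points with $x\in\{0,t\}$ are excluded.
\end{enumerate}
\end{theorem}

The proof also identifies the shape of the solution. By Proposition~\ref{prop:path} below, $v$ is uniformly close, on the whole macroscopic window, to the profiles of \S\ref{sec:slow} placed along the lines of the diagram.

\subsection{The lifetime of the pulse}
Start from the fast pulse. Define its \emph{lifetime} $\mathfrak t_\sigma$ as the supremum of all $t$ for which some continuous path $x\colon[0,t]\to\R$ satisfies $v(t',x(t'))\ge v_b/2$ for all $t'\le t$.

\begin{corollary}\label{cor:life}
For every $t>0$ we have $\PP[\mathfrak t_\sigma>Lt]\to e^{-2t^2}$. In particular $\sigma^2\log\mathfrak t_\sigma\to E$ in probability.
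\end{corollary}

The law is not exponential, and the exponent is half that of the nucleation rate $2/(c_0L^2)$. The reason is that the pulse is killed by a wave born far away.

\subsection{Fluctuations of the spike count}
For flat PNG, $\PP[\mathfrak n(t,0)\le2t+2^{-2/3}t^{1/3}r]\to F_1(r)$ as $t\to\infty$, where $F_1$ is the GOE Tracy-Widom distribution function \cite{BR,PS}; see \cite[\S2.2]{FP} for this normalization. With Theorem~\ref{th:main}(b) this gives the following.

\begin{corollary}
Starting from rest,
\[
\lim_{t\to\infty}\lim_{\sigma\to0}\PP\big[n_\sigma(Lt,0)\le2t+2^{-2/3}t^{1/3}r\big]=F_1(r).
\]
\end{corollary}

\section{Proofs of main results}\label{sec:proofs}

\subsection{Action and local solutions}
Put
\[
\ell=\eps^{-2}\sigma^{-1},\qquad\tau_\sigma=(6/\lambda_1)\log\ell,\qquad\delta_\sigma=C\sigma\sqrt{\log\ell},\qquad\eta_\sigma=(\delta_\sigma^2+\eps\tau_\sigma)^{1/4}.
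\]
By \eqref{regime}, $\sigma^2\log\ell\to0$ and $\eta_\sigma\to0$. The points $p=(t_p,x_p)\in\ell\mathbb Z^2$ are called \emph{nodes}. Distances are taken in the maximum norm, and $Q_p(k)$ is the square of radius $k\ell$ around $p$.

Gaussian tail bounds on unit squares give $\PP[\|Z^Q\|_\infty\le\delta_\sigma]\ge\frac12$ for all rectangles $Q$ with sides at most $200\ell$, if $C$ is large. The \emph{action} of $Q$ is
\[
\cA(Q)=\min\big\{\|g\|_{L^2}^2:\ g\in L^2(Q),\ \|Z^Q-\cG g\|_\infty\le\delta_\sigma\big\}.
\]
Borell's inequality \cite{Borell} states that a set of Gaussian measure at least $\frac12$, enlarged by the Cameron-Martin ball of radius $r$, has measure at least $1-e^{-r^2/2}$. Hence
\begin{equation}\label{borell}
\PP[\cA(Q)>I]\le e^{-I/(2\sigma^2)} .
\end{equation}
Wherever a bounded solution is driven by $\one_Q\xi$, the function $w=u-(Z^Q-\cG g)$ satisfies \eqref{weq} with errors $O(\delta_\sigma)$.

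A node $p$ is \emph{critical} if $\cA(Q)>3E$ for some rectangle $Q\subset Q_p(2)$ with nodes as corners. This has probability at most $Ce^{-3E/(2\sigma^2)}$. Two nodes at distance at least $4\ell$ are critical independently.

The \emph{local solution} $(u^p,v^p)$ starts from rest and is driven by $\one_{Q_p(100)}\xi$, where $\xi$ is now a white noise on all of $\R^2$. By Lemma~\ref{lem:y}(a) we can fix $\beta'<\beta$ and $\mu'\in[-\eta_1,0)$ such that $\sup(h_-(\mu')+y)$ stays below $\beta'$, by a fixed margin, for all controls with $\|g\|^2\le3E$. The \emph{onset} of $u^p$ is the earliest point, leftmost in case of a tie, at which $u^p=\beta'$.

The node $p$ \emph{fires} if $u^p$ exceeds $(1+\beta)/2$ at some time and its onset lies in $Q_p(10)$. It is \emph{marked} if it fires and no lexicographically smaller node within distance $30\ell$ fires. We define
\begin{equation}\label{defL}
\pi_\sigma=\PP[p\text{ is marked}],\qquad L=\ell\sqrt{2/(c_0\pi_\sigma)} .
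\end{equation}

\begin{lemma}\label{lem:local}
There is $\delta'_\sigma\to0$ with the following property. Let $Q=Q_p(100)$ and let $g\in L^2(Q)$ satisfy $\|Z^Q-\cG g\|_\infty\le\delta_\sigma$ and $\|g\|^2\le7E$. Let $y$ solve \eqref{yeq} with $\mu=0$, and let $(t_1,x_1)$ be the first point at which $y=\beta-\delta'_\sigma$, with $t_1=\infty$ if there is none. Then, uniformly in the noise and in $g$:
\begin{enumerate}[(a)]
\item For $t\le t_1$ we have $|v^p|\le\eta_\sigma$ and $u^p-y\to0$, and $\int^{t_1}\|y\|_\infty^4dt\le\tau_\sigma$.
\item If $t\le t_1$ and $u^p(t,x)\ge\beta'$, then the node nearest to $(t,x)$ is critical and lies in $Q_p(102)$.
\item If $\|g\|^2\le4E+o(1)$ and $t_1<\infty$, then $\|g\one_{t>t_1}\|\to0$ and $u^p(t_1,x_1+\cdot)\to\phi$ uniformly.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Stop when $|v^p|$ reaches $\eta_\sigma$. Until then $z=w-y$ satisfies
\[
|\partial_tz-\partial_x^2z-f(z)|\le C\|y\|_\infty|z|+C\eta_\sigma\le\big(\tfrac a4+C\|y\|_\infty^4\big)|z|+C\eta_\sigma .
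\]
Since $f'(0)=-a$, barriers that are constant in space give $|z|\le C\eta_\sigma\exp(C\int\|y\|^4_\infty)$ as long as this bound is small. By Lemma~\ref{lem:y}(b) we can let $\delta_\sigma'\to0$ so slowly that the bound tends to zero and $\int\|y\|_\infty^4\le\tau_\sigma$. Then $\sup_xw\le u_L$ outside a set of times of measure $O(\tau_\sigma)$. Lemma~\ref{lem:damp} yields
\begin{equation}\label{vsmall}
|v^p|^2\le C(\delta_\sigma^2+\eps\tau_\sigma)=C\eta_\sigma^4 .
\end{equation}
So the stopping never occurs.

(b) Otherwise the noise that drives $u^p$ has action at most $3E$ within distance $\ell$ of $(t,x)$. By (a), $u^p$ is uniformly small at some time in $[t-\ell/2,t-\ell/4]$. Lemma~\ref{lem:bar}(a), started at that time with $\mu=\mu'$ and $s=1$, gives $u^p(t,x)<\beta'$.

(c) Put $\omega(y)=\operatorname{sign}(y)\sqrt{2W(y)}$ for $y\le\beta$. At time $t_1$,
\begin{equation}\label{MM}
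\cE(y)=2\int_0^{\beta-\delta'_\sigma}\omega+\frac12\int\big(\partial_xy+\operatorname{sign}(x-x_1)\,\omega(y)\big)^2dx\ge E-o(1).
\end{equation}
Compare this with the identity in Lemma~\ref{lem:y}(a). We find that $\|g\one_{t>t_1}\|\to0$, that $\cE(y(t_1))\to E$, that the last integral in \eqref{MM} tends to zero, and that $\partial_ty+N(y)=2N(y)+g\to0$ in $L^2(\{t<t_1\})$.

The functions $y$ are bounded, $\partial_xy$ is bounded in $L^\infty_tL^2_x$, and $\partial_ty$ is bounded in $L^2$. So along a subsequence $y(t_1-t,x_1+x)$ converges locally uniformly on $\{t\ge0\}$. The limit $Y\le\beta$ solves $\partial_tY=\partial_x^2Y+f(Y)$. By \eqref{MM}, $Y(0,\cdot)$ is $\phi$, possibly with an interval of height $\beta$ inserted at its maximum. Inside such an interval $\partial_tY(0,\cdot)=f(\beta)>0$, contradicting $Y\le\beta$. Hence $Y(0,\cdot)=\phi$. As $\phi$ carries all of the energy and $W(y)\ge0$, the convergence at time $t_1$ is uniform on $\R$.
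\end{proof}

In the situation of (c), $|v^p|\le\eta_\sigma+C\eps\tau_\sigma\to0$ up to the time
\[
t_2=t_1+2\tau_\sigma .
\]
After subtracting $\cG(g\one_{t>t_1})=o(1)$ from $w$, we can apply Lemma~\ref{lem:exit} on $[t_1,t_2]$. We always do so with $\vartheta=\vartheta_1/2$.

\subsection{Poisson nucleation}
\begin{lemma}\label{lem:poisson}
We have $\sigma^2\log\pi_\sigma\to-2E$ and $\PP[p\text{ fires}]\le C\pi_\sigma$. In the coordinates $(t/L,x/(c_0L))$, the marked nodes converge in law to a Poisson process of intensity $2$.
\end{lemma}

\begin{proof}
If $\cA(Q_p(100))\le4E-\delta$, then $t_1=\infty$ for small $\sigma$, and $u^p\le\beta+o(1)$. By \eqref{borell}, $\limsup\sigma^2\log\PP[p\text{ fires}]\le-2E$.

For the lower bound let $\psi>0$ be the principal eigenfunction of $\partial_x^2+f'(\phi)$, and let $m>0$ be small. The Nagumo solution $U$ starting from $\phi-m\psi$ tends to zero uniformly, hence in $H^2$, while the solution starting from $\phi+m\psi$ tends to $1$ locally (see the proof of Lemma~\ref{lem:exit}). The control $-2\partial_tU(t_*-t)$ steers $U(t_*)$ to $\phi-m\psi$. Its squared norm is $4\cE(\phi-m\psi)-4\cE(U(t_*))$. Linear interpolation in unit time from $0$ to $U(t_*)$, and from $\phi-m\psi$ to $\phi+m\psi$, costs arbitrarily little if $t_*$ is large and $m$ is small.

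After truncation we obtain a compactly supported $g_0$ with $\|g_0\|^2\le4E+\delta$ whose response $y$ exceeds $(1+\beta)/2$. Place its support at $p$. By the Cameron-Martin formula and the symmetry of balls,
\[
\PP\big[\|Z^{Q_p(100)}-\cG g_0\|_\infty\le\delta_\sigma\big]\ge\tfrac12e^{-(4E+\delta)/(2\sigma^2)} .
\]
On this event $(u^p,v^p)$ is $o(1)$ before $g_0$ acts, by Lemma~\ref{lem:local}(a). Afterwards $u^p$ follows $y$ on bounded time intervals. So $p$ fires.

Outside an event of probability $Ce^{-3E/\sigma^2}$, all nodes $p'\in Q_p(400)$ have $\cA(Q_{p'}(100))\le7E$, and the critical nodes in $Q_p(420)$ are within $4\ell$ of each other. By Lemma~\ref{lem:local}(b), each firing node in $Q_p(400)$ is then within $11\ell$ of a critical node, so any two are within $26\ell$ of each other. Therefore
\[
\PP[p\text{ fires}]\le C\pi_\sigma+Ce^{-3E/\sigma^2},\qquad\PP[p,p'\text{ are both marked}]\le Ce^{-3E/\sigma^2}
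\]
for distinct $p,p'$ at distance at most $300\ell$. The first two claims follow, and $\sigma^2\log L\to E$.

The mark at $p$ is independent of all marks at distance more than $300\ell$. The Chen-Stein bound \cite[Theorem~2]{AGG} now shows that, on a region of diameter $O(L)$, the marks are within total variation distance $C(L/\ell)^2(\pi_\sigma^2+e^{-3E/\sigma^2})\to0$ of independent Poisson variables of mean $\pi_\sigma$. The intensity is given by \eqref{defL}.
\end{proof}

Choose $\delta''_\sigma\to0$ with $L^2\exp(-(4E+\delta_\sigma'')/(2\sigma^2))\to0$. From now on $g$ is the minimizer in $\cA(Q_p(100))$. Call $p$ \emph{undecided} if $\|g\|^2\le4E+\delta''_\sigma$, the onset lies in $Q_p(10)$, $(t_1,x_1)\in Q_p(20)$, and $u^p$ $\vartheta_1$-lingers on $[t_1,t_1+\tau_\sigma+1]$.

\begin{lemma}\label{lem:undecided}
$\PP[p\text{ is undecided}]=o(\pi_\sigma)$.
\end{lemma}

\begin{proof}
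For an integer square $e=[t_0,t_0+1]\times[x_0,x_0+1]\subset Q_p(21)$, let $A_e$ be the event that $p$ is undecided with $t_0=\lceil t_1\rceil$ and $x(t_0)\in[x_0,x_0+1]$. Write $\xi=\xi^\perp+N_e\one_e$, where $N_e$ is standard normal and independent of $\xi^\perp$. Fix $\xi^\perp$, and regard $A_e$ as a set of values of $N_e$.

Let $\nu\in A_e$ and $\nu<\nu'\le\nu+3\sigma$. The solution $u'$ for the value $\nu'$ agrees up to time $t_0$ with the solution for $\nu$. So it has the same onset. Its extra forcing $d\one_e$ has $d=\sigma(\nu'-\nu)\le3\sigma^2$, so Lemma~\ref{lem:exit} applies to $u'$ on $[t_1,t_2]$ as well. Suppose that $\nu'\in A_e$, or that $u'$ does not exit upward by time $t_0+\tau_\sigma$. Then condition (ii) of Lemma~\ref{lem:sep} holds, and
\[
\nu'-\nu\le C\sigma^{-1}\ell^{-6}\le\sigma\ell^{-3}.
\]

Divide the line into consecutive intervals $I_j$ of length $\sigma$. If $I_j$ meets $A_e$, it follows that $I_j\cap A_e$ has diameter at most $\sigma\ell^{-3}$, and that $p$ fires for every $\nu'\in I_{j+2}$. On $\{|\nu|\le\sqrt{8E}/\sigma\}$ the normal density changes by a bounded factor over distances $3\sigma$. Summing over $j$ and integrating over $\xi^\perp$ gives
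\[
\PP[A_e]\le C\ell^{-3}\,\PP[p\text{ fires}]+Ce^{-4E/\sigma^2}.
\]
There are $O(\ell^2)$ squares $e$, so Lemma~\ref{lem:poisson} finishes the proof.
\end{proof}

\subsection{Reduction to pulse tracks}
Fix $\Lambda$ and let $\cD$ be as in Proposition~\ref{prop:exist}, with nodes as corners. In this subsection $(u,v)=(u^\cD,v^\cD)$, and only nodes within $10^4\ell$ of $\cD$ are considered. The \emph{good event} is defined by four conditions.
\begin{enumerate}[(G1)]
\item $\|Z^\cD\|_\infty\le C$.
\item Every node has $\cA(Q_p(100))\le4E+\delta''_\sigma$, and no node is undecided.
\item Critical nodes within $10^4\ell$ of each other are within $4\ell$. No critical node is within $10^4\ell$ of $\partial\cD$.
\item Let $t\in\ell\mathbb Z$, and suppose that $\{x:v(t,x)\ge v_b/2\}$ meets at most $1/\sigma$ intervals of the grid $\ell\mathbb Z$. Then no node with time in $[t+2\ell,t+10^3\ell]$ and position within $10^3\ell$ of this set is critical.
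\end{enumerate}
Its probability tends to one. For (G2) use \eqref{borell} and Lemma~\ref{lem:undecided}. Condition (G3) fails with probability at most $CL^2e^{-3E/\sigma^2}+CLe^{-3E/(2\sigma^2)}$. In (G4), criticality of the nodes in question is independent of $v(t,\cdot)$, so the failure probability is at most $C\sigma^{-1}Le^{-3E/(2\sigma^2)}$.

On the good event the critical nodes form isolated \emph{clusters}. Each marked node is within $11\ell$ of a cluster, and a cluster has at most one marked node. Let the \emph{center} $p$ of a cluster be this node if it exists, and any node of the cluster otherwise. We call $Q_p(17)$ the \emph{core}. By Lemma~\ref{lem:local}(b), the onset of $u^p$ and the point $(t_1,x_1)$ lie in $Q_p(16)$, if they exist. In fact the onset lies in $Q_p(10)$ for both kinds of center. Since $p$ is not undecided, Lemmas~\ref{lem:exit} and~\ref{lem:local} leave two alternatives.

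\begin{itemize}
\item[(F)] \emph{The center is not marked.} Then no node near the cluster fires, so $t_1=\infty$ or the exit is downward. At all times $v^p=o(1)$, and $\sup_xu^p\le u_L/2$ outside a set of times of measure $O(\tau_\sigma)$. After a downward exit this follows by continuing the stopping argument that gave \eqref{vsmall}.
\item[(M)] \emph{The center is marked.} Then the exit is upward, since otherwise $u^p$ would never exceed $(1+\beta)/2$. The bounds in (F) hold up to time $t_2$. We call $(t_1,x_1)$ a \emph{birth point}.
\end{itemize}

An \emph{$\eta$-track system} is a family of Lipschitz paths $x(t)$, $t\le2\Lambda L$, with reciprocal velocities within $\eta/c_0$ of $\pm1/c_0$. One path of each direction starts at every birth point. If the initial state is the pulse, one more path continues the position of its front for $t\le0$. Paths stop when they meet.

A vertical line in the slow plane crosses the tracks at times $T_1<T_2<\dots$. Put $B_m=T_m+D(r)$, where $r$ is the slow horizontal distance to the birth point of the track crossed, and $D=S_b$ for the initial track. Define $V$ as in \S\ref{sec:slow}, using the most recent crossing.

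The system is \emph{admissible up to slow time $j$} if two conditions hold for $S\le j$. First, $|v-V|\le\eta$. Second, in every unit square of the slow plane, the inequalities
\[
u\le u_L\ \text{ for }S\notin\textstyle\bigcup_m[T_m-\eta,B_m+\eta],\qquad u\ge u_R\ \text{ for }S\in\bigcup_m[T_m+\eta,B_m-\eta]
\]
hold outside a set of fast times of measure at most $(\tau_\sigma/\eps)^{1/2}$. Note that $\tau_\sigma\ll(\tau_\sigma/\eps)^{1/2}\ll1/\eps$.

\begin{proposition}\label{prop:path}
Let $\sigma_n\to0$, and for each $n$ take a sample in the good event. Suppose that the rescaled marked nodes in $\cD$ converge to a finite set $\mathcal P$ in the interior of the limiting rectangle. Suppose also that no two points of $\mathcal P\cup\{0\}$ lie on a line of velocity $\pm1$. Then there are $\eta_n\to0$ and $\eta_n$-track systems that are admissible up to slow time $\eps\Lambda L$.
\end{proposition}

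\begin{proof}
Fix a small $\eta<\eta_*/2$, depending on $\mathcal P$. Every $\eta$-track system then has the same collisions as the diagram of $\mathcal P$. Tracks that share neither a birth point nor a collision stay at distance at least $\kappa L$ from each other, as subsets of space-time.

By the properties of the fast pulse, some $\eta$-track system is admissible up to time $0$. Let $j_n\le\eps\Lambda L$ be the largest integer up to which some $\eta$-track system is admissible, and fix such a system. Let $z_n$ be any points with slow times at most $j_n+O(1)$. We claim that the solution, centered at $z_n$, converges along a subsequence to a pattern.

\step{Step 1: calm points} Call $(z_n)$ \emph{calm} if it lies outside all cores, or if it lies in the core of a marked center and the slow time elapsed since $t_1$ tends to infinity. In the first case the nearest node is not critical. In the second case Lemma~\ref{lem:local}(c) applies. Either way the centered sequence has action at most $3E$ on $\R^2$, because $\eps\ell\to\infty$.

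No birth point is at bounded slow distance from $z_n$. By the separation of the tracks, the centered track system converges along a subsequence to an $\eta$-drifting pattern. By admissibility the limit is $2\eta$-close to it on a half-plane $\{S<S_0\}$. Proposition~\ref{prop:rigid}(a) proves the claim.

\step{Step 2: tracks avoid clusters} Let $p$ be a center whose core begins before slow time $j_n+O(1)$. We show that only tracks born at this cluster can meet $Q_p(100)$. By (G3), any other track meeting $Q_p(100)$ would exist long before time $t=t_p-200\ell$. At time $t$ it would be within $400\ell$ of $x_p$. By admissibility, $v(t,\cdot)\ge v_b/2$ somewhere within $O(1/\eps)$ of it, and $\{v(t,\cdot)\ge v_b/2\}$ meets only boundedly many grid intervals. This contradicts (G4).

\step{Step 3: coupling in a core} For such a center and any fixed $C_0$, let $\bar t$ be the minimum of $t_p+18\ell$, of $(j_n+C_0)/\eps$, and, in case (M), of $t_2$. Let $O$ be the part of $Q_p(90)\setminus Q_p(18)$ with $t\le\bar t$. All sequences in $O$ are calm and far from the tracks, so their limit is the rest pattern.

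Apply the last statement of Proposition~\ref{prop:rigid}(c) to each slow unit square meeting $O$, with the control of the nearest node. Only boundedly many nodes occur, and the squares $[-5,5]^2$ overlap boundedly. Summing, we find that the times at which $u>u_L/2$ somewhere in $O$ have bounded measure.

Let $t'$ be the first time in $[t_p-18\ell,\bar t\,]$ at which $|u-u^p|\ge u_L/4$ for some $|x-x_p|\le30\ell$, or $t'=\bar t$ if there is none. On $Q_p(90)\cap\{t\le t'\}$, both $u$ and $u^p$ are at most $3u_L/4$ outside a set of times of measure $O(\tau_\sigma)$. They are driven by the same noise there. Lemma~\ref{lem:damp}, applied to the difference from time $t_p-90\ell$ with $R=\ell$, gives
\[
G(t)\le C\eps^{-1}e^{C\tau_\sigma}\big(e^{-\eps\gamma\ell}+e^{-\kappa\ell}\big)\to0\qquad\text{for }t\in[t_p-30\ell,t'],\ |x_0-x_p|\le80\ell .
\]
Here we used that $\eps^{-1}e^{C\tau_\sigma}$ is a power of $\ell$ at most, while $\eps\ell\ge\sqrt\ell$. The difference $u-u^p$ is uniformly H\"older continuous. Hence $t'=\bar t$, and
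\begin{equation}\label{couple}
|u-u^p|+|v-v^p|\to0\qquad\text{uniformly on }Q_p(30)\cap\{t\le\bar t\}.
\end{equation}

Now let $(z_n)$ lie in cores and not be calm. In case (F), and in case (M) if $z_n$ precedes $t_1$ by a diverging slow time, \eqref{couple} shows that the limit is the rest pattern.

Otherwise we may center time at $t_1$, and space at $x_1$ if $x_1$ is at bounded slow distance from $z_n$. We check the hypotheses of Proposition~\ref{prop:rigid}(b). The action after $t_1$ is zero by Lemma~\ref{lem:local}(c). By \eqref{couple}, $\lv=\uv=0$ on $\{S\le0\}$, the half-plane $\{S<0\}$ is low, and $u(t_1)=\phi(\cdot-x_1)+o(1)$. Lemma~\ref{lem:bar}(a), started at $t_1$ with $\mu=-\eta_1$ and $s=1$, gives $u\le u_L$ for a short slow time at any positive slow distance from $x_1$. Finally, the upward exit produces, within slow distance $o(1)$ of the birth point, an arbitrarily long interval on which $u$ is arbitrarily close to $1$. By the mirror image of Lemma~\ref{lem:bar}(a), the birth point lies in $\cl\Omega_+$. So the limit is the birth pattern or the rest pattern, and the claim is proved.

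\step{Step 4: improving the tracks} By the claim, near every point with slow time at most $j_n+1$ the solution is uniformly $o(1)$-close to a pattern, on slow squares whose size tends to infinity. The front of this pattern is within $O(\eta)$ of the tracks on bounded sets. Indeed, the two are that close before time $j_n$, or they start from the same birth point.

For each track consider the integer slow times $1\le j\le j_n+1$ in its lifetime that are at least one unit after its birth. At each of them, move the track to the corresponding straight line of the local pattern. Keep the birth points, interpolate linearly, and continue with velocity $\pm c_0$ after the last such time until the path meets another one. Consecutive positions lie within $o(1)$ of one line of velocity $\pm c_0$. So we obtain an $o(1)$-track system.

Centered at any $z_n$ with slow time at most $j_n+1$, the new system converges to the same pattern as the solution. The exceptional times in a unit square have measure $O(\tau_\sigma)$, by Proposition~\ref{prop:rigid}(c) and Step~3. Hence the new system is admissible up to time $j_n+1$ with tolerance $o(1)$. By the maximality of $j_n$, we must have $j_n+1>\eps\Lambda L$.
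\end{proof}

\subsection{Convergence to polynuclear growth}
\begin{proof}[Proof of Theorem~\ref{th:main}]
Lemma~\ref{lem:poisson} gives $\sigma^2\log L\to E$. Fix a bounded window. Take $\Lambda$ so large that its backward light cone lies in the rescaled $\cD$, and that $v-v^\cD\to0$ on the window by Proposition~\ref{prop:exist}.

Given $\sigma_n\to0$, use Lemma~\ref{lem:poisson} and the Skorokhod representation to couple the noises so that the rescaled marks converge almost surely to a Poisson process. Along a subsequence, the good event and the event in Proposition~\ref{prop:exist} hold eventually, almost surely. Proposition~\ref{prop:path} then applies. The rescaled tracks converge uniformly to the lines of the PNG diagram, and $v-V\to0$ uniformly on the window.

After each crossing, $V$ increases from $0$ to at least $v_b$ and then decreases to $0$, falling below $v_b/4$ within a bounded slow time. Thus the excited set and the tracks lie within $O(1/\eps)=o(L)$ of each other, and each crossing gives exactly one upcrossing. This proves (a). It also proves (b), because almost surely the point $(t,x)$ is not on the diagram and no vertex lies on $[0,t]\times\{x\}$.
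\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:life}]
We use the same coupling. Up to the collision, the initial track delayed by the time $S_b/\eps$ is a path along which $v=v_b+o(1)$. Conversely, any path in the excited set stays within $O(1/\eps)$ of the initial track. It must end within time $O(1/\eps)$ of the collision, because all other tracks are far away. So $\mathfrak t_\sigma/L$ converges to the lifetime of the initial line of $\mathcal X$.

Among the Poisson points $(t',x')$ with $x'>t'$, take the one that minimizes $x'+t'$. Its left-moving line meets no other line before the initial one, and it kills the initial line at time $(x'+t')/2$. Survival up to time $t$ therefore means that the triangle with vertices $(0,0)$, $(t,t)$, $(0,2t)$ contains no Poisson point. This triangle has area $t^2$.
\end{proof}

\section{Conclusions \& Outlook}\label{sec:outlook}
Under weak white noise, the FitzHugh-Nagumo medium reduces to a gas of pulses whose only random ingredient is Poisson nucleation. Propagation failure and splitting of an isolated pulse have action above $3E$, and for this reason they do not occur during its lifetime.

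Three questions remain open. First, we do not treat fixed $\eps$. We expect the solution to spend a time of order $\log(1/\sigma)$ near the nucleus. The condition $\eps\log(1/\sigma)\to0$ keeps $v$ frozen during that time, and without it the threshold dynamics of the full system would enter. Second, the scale $L$ is defined by \eqref{defL} and evaluated only logarithmically; we give no prefactor. Third, the Tracy-Widom law is obtained in an iterated limit. Its validity as $t\to\infty$ at fixed $\sigma$ is not claimed.

\appendix
\section{Proofs of auxiliary results}\label{sec:app}

\subsection{Existence and uniqueness of solutions}
\begin{proof}[Proof of Lemma~\ref{lem:damp}]
Let $x_0=0$. Let $\rho$ be $e^{-\kappa\sqrt{1+x^2}}$ times a smooth cutoff that equals one for $|x|\le R-1$. Then $\rho''\le\kappa^2\rho+Ce^{-\kappa R}\one_{R-1\le|x|\le R}$. The coupling terms cancel in
\[
\frac d{dt}\int\rho\Big(w^2+\frac{q^2}\eps\Big)=-2\int\rho(\partial_xw)^2+\int(\rho''+2b\rho)w^2-2\gamma\int\rho q^2+2\int\rho(wr_1+qr_2).
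\]
Moreover $\frac d{dt}q(t,0)^2/\eps\le-\gamma q(t,0)^2+Cw(t,0)^2+C\|r_2\|_\infty^2$, and $w(t,0)^2\le C\int\rho(w^2+(\partial_xw)^2)$. For small $\kappa$ and $\eps$, Young's inequality gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exist}]
Let $m(x)=M_0(1+x^2/L^2)^{1/2}$ with $M_0\ge1$ and $L\in[1,\infty]$, so that $|m''|\le m$. If $Z$ is bounded and $|Z|\le m$, the region $|w|\le Km$, $|v|\le(K+2)m/\gamma$ is invariant for large $K$, since the cubic term dominates at $|w|=Km$. This gives global bounded solutions for bounded $Z$.

In general, multiply $Z$ by spatial cutoffs. Almost surely $|Z|\le m$ on a given time interval for some $M_0$, so the approximations obey a common weighted bound. Suppose that two solutions are bounded by $M$ and have the same data and the same noise for $|x-x_0|\le R$. Lemma~\ref{lem:damp}, with $\cB$ the whole time interval, gives $G(t)\le CM^2e^{Ct-\kappa R}$ for their difference. This proves convergence of the approximations, and uniqueness.

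If $\sigma^2\log L$ is bounded and $M_0$ is large, Gaussian tail bounds give $|Z|\le m$ for $t\le\Lambda L$, and $|Z^\cD|\le M_0$, with probability tending to one. The last assertion follows from the same estimate with $R=\Lambda L/2$.
\end{proof}

\subsection{The scalar equation with a control}
\begin{proof}[Proof of Lemma~\ref{lem:y}]
We have $\frac d{dt}\cE=-\langle N,N+g\rangle$, which is the identity in (a). While $y\le\beta_\mu$, we have $2\int_0^{\sup y}\sqrt{2W_\mu}\le\cE(y)\le I/4$. Continuity in time gives the rest of (a).

For $y\le\beta_\mu-\delta$ we have $W_\mu(y)\ge\kappa y^2$. So $y$ is bounded in $H^1$. Since $\frac d{dt}\cE\le\frac12(\|g\|_2^2-\|N\|_2^2)$, also $\int\|N\|_2^2dt\le\|g\|_{L^2}^2$. Integrate $\partial_x(\frac12(\partial_xy)^2-W_\mu(y))=N\partial_xy$ up to a maximum point of $|y|$. This gives $\kappa\|y\|_\infty^2\le\|\partial_xy\|_2\|N\|_2$, and (b) follows.
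\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bar}]
Write $F=F_\mu$. The function $z=w-h_-(\mu)-y$ satisfies $|z|<M'$ for some $M'$. We have $|F(z+y)-F(y)-F(z)|\le C|y||z|$. So for every $\kappa_1>0$,
\begin{equation}\label{zeq}
\partial_tz\le\partial_x^2z+F(z)+(\kappa_1+J(t))|z|+\delta,\qquad J=C(\kappa_1)\|y\|_\infty^4 .
\end{equation}
By Lemma~\ref{lem:y}, $\int J\,dt\le J_0$ with $J_0$ independent of $t_1$.

(a) We need a piecewise smooth Lipschitz function $P$ on $(0,M']$ with
\begin{equation}\label{Pineq}
\kappa_2z\le P(z)\le Cz,\qquad PP'-sP+F\le-\kappa_2z .
\end{equation}
Take $P(z)=z\max\{(k+\theta-z)/\sqrt2,\ \theta^3\}$ with small $\theta>0$. On the first branch,
\[
PP'-sP+F=-z\Big[\Big(\frac{s-c(\mu)}{\sqrt2}-\frac\theta2\Big)(k+\theta-z)+\theta(z-k_0)\Big].
\]
The bracket is affine in $z$ and positive at $z=0$ and $z=k+\theta$. On the second branch $z\ge k+\theta/2$, and the expression is at most $z(\theta^6+|s|\theta^3-\theta^2/4)$. This proves \eqref{Pineq}.

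Let $\Psi'=-P(\Psi)$ with $\Psi(0)=M'$, so that $\Psi$ decays exponentially. Let $\langle x\rangle$ be smooth and equal to $|x|$ for $|x|\ge1$. For small $q\ge0$ we have $F(\Psi+q)\le F(\Psi)-\kappa_3q+C\Psi q$. Take $\kappa_1=\frac12\min\{\kappa_2,\kappa_3\}$ and define
\begin{gather*}
\bar z=\Psi(\zeta(t)-\langle x\rangle)+q(t),\qquad\zeta(t)=x_1-st-\kappa_2^{-1}\int_0^tJ,\\
q'=(J-\kappa_3/2)q+2\delta,\qquad q(0)=\delta .
\end{gather*}
Then $q\le Ce^{J_0}\delta$. For $|x|\ge1$,
\[
\partial_t\bar z-\partial_x^2\bar z-F(\bar z)-(\kappa_1+J)\bar z-\delta\ge(\kappa_2-\kappa_1-Cq)\Psi+\delta\ge\delta
\]
if $\delta$ is small. For $|x|\le1$ there is an additional error $O(\Psi)$, which is less than $\delta$ if $R$ is large. Also $\bar z\ge z$ at $t=0$ and at $|x|=\zeta(t)$. The weak comparison principle gives $z\le\bar z$, which is the claim. All constants can be chosen uniformly on the stated range of $\mu$.

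(b) By Lemma~\ref{lem:y}(b), $z\le k-\theta/2$ outside a set of times of bounded measure. Let $P_0=z(k-z)/\sqrt2$, so that $P_0'+F/P_0=c(\mu)$. On $(0,k-\theta/2]$ put $P=P_0-\lambda ze^{6z/\theta}$, with $\lambda>0$ so small that $P\ge\theta z/4$. Then
\[
P'+\frac FP=c(\mu)-\lambda e^{6z/\theta}\Big(1+\frac{6z}\theta-\frac{\sqrt2\,z(z-k_0)}P\Big)\le c(\mu)-\lambda .
\]
Thus \eqref{Pineq} holds on this interval for all $s\ge c(\mu)-\lambda/2$. The number $\lambda_\theta=\lambda/2$ can be chosen independently of $\mu$.

Extend $P$ by keeping $P(z)/z$ constant. Add to $J$ a large constant times the indicator of the exceptional times. At those times the faster motion of $\zeta$ restores the supersolution inequality for all values of $\Psi$, provided the constant in the definition of $\zeta$ is increased. At all other times the comparison argument uses the inequality only where $z>\bar z$, and there $\Psi<k-\theta/2$. The rest of the proof is unchanged.
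\end{proof}

The operator $\cL=\partial_x^2+f'(\phi)$ has essential spectrum $(-\infty,-a]$. Its kernel is spanned by $\phi'$, which has one zero. So it has exactly one positive eigenvalue $\lambda_0$, with an $L^2$-normalized eigenfunction $\psi>0$. By the theory of sectorial operators \cite{Henry}, for bounded continuous $\omega$,
\begin{equation}\label{semigroup}
e^{t\cL}\omega=e^{\lambda_0t}\langle\omega,\psi\rangle\psi+\frac{\langle\omega,\phi'\rangle}{\|\phi'\|_2^2}\,\phi'+O\big(e^{-\kappa t}\|\omega\|_\infty\big)\qquad\text{in }L^\infty .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:exit}]
For small $\kappa_0>0$ the function $\chi=\psi-\kappa_0$ satisfies $\chi(0)>0$ and $\cL\chi\ge\kappa>0$ on $\R$. For small $m>0$, therefore, $\phi+m\chi$ is a strict subsolution of the Nagumo equation and $\phi-m\chi$ is a strict supersolution.

The bounded stationary solutions are $0$, $a$, $1$, the translates of $\phi$, and periodic solutions oscillating about $a$ below $\beta$. The solution starting from $\phi+m\chi$ increases to one that exceeds $\beta$, hence locally uniformly to $1$. The solution starting from $\phi-m\chi$ decreases to one that is below $\beta$ and small at infinity, hence to $0$. This convergence is uniform by Dini's theorem on $[-\infty,\infty]$.

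Suppose that $\|w_n-\phi\|_\infty\le\vartheta'$ at some time, up to translation. Apply \eqref{semigroup} over a time $t_*$ and absorb the multiple of $\phi'$ in a translation of size $O(\vartheta')$. At the end of the step,
\[
w_n=\phi+m'\psi+\varrho,\qquad\|\varrho\|_\infty\le Ce^{-\kappa t_*}\vartheta'+C(t_*)\vartheta'^2+o(1),
\]
for some $m'\in\R$. During the step $w_n$ stays within $C(t_*)\vartheta'$ of $\phi$. Put $m=\vartheta'/(2\|\psi\|_\infty)$. Choose $t_*$ large, and then $\vartheta'\ll\vartheta$, so that $\|\varrho\|_\infty\le\min\{m\kappa_0,\vartheta'/2\}$.

If $|m'|\le m$, we repeat the step. Linear interpolation of the successive translations gives the path $x(t)$. If $m'>m$, then $w_n\ge\phi+m\chi$. If $m'<-m$, then $w_n\le\phi-m\chi$. In these two cases we stop. Comparison and continuous dependence on bounded time intervals give (up) and (down), respectively. For the statements about all later times, note that $\phi-m\chi$ and the constant $u_L/4$ remain supersolutions under the perturbation $r_n$.
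\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sep}]
Let $\vartheta_2$ be small and $\vartheta_1=\vartheta_2^2$. Put $\omega=u'-u$ and $q=v'-v$, which lie in $L^2$. Define
\[
m=\langle\omega,\psi(\cdot-x(t))\rangle,\qquad H^2=\|\omega\|_2^2+\|q\|_2^2/\eps,\qquad\eta=\vartheta_2+\sqrt\eps .
\]
As long as $\|\omega\|_\infty\le\vartheta_2$, the equation for $\omega$ has the coefficient $f'(\phi(\cdot-x(t)))+O(\vartheta_2)$. Since $\cL\le0$ on $\psi^\perp$,
\[
m'\ge\lambda_0m-C\eta H+\kappa d\one_{t<t_0+1},\qquad(H^2)'\le2\lambda_0m^2+C\eta H^2+2dH\one_{t<t_0+1}.
\]
For $t\le t_0+1$ this gives $H\le Cd(t-t_0)$ and $m\ge\kappa d(t-t_0)$. Hence $m\ge2\kappa_1H$ there, with $\kappa_1\in(0,\frac12)$ independent of $\vartheta_2$. For later times,
\[
(m^2-\kappa_1^2H^2)'\ge2\lambda_0(1-\kappa_1^2)m^2-C\eta H^2 .
\]
So for small $\eta$ the cone $m\ge\kappa_1H$ is invariant, and $m'\ge\lambda_0m/2$.

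Suppose that $\|\omega\|_\infty$ reaches $\vartheta_2$ at a first time $t\le t_0+\tau$. For $d\le\vartheta_2$, parabolic regularity gives $\|\partial_x\omega\|_\infty\le C\vartheta_2$. Hence $m\ge\kappa_1\|\omega\|_2\ge\kappa\vartheta_2$. On the other hand, for some $x'$,
\[
\phi(\cdot-x(t))-2\vartheta_2\le u'(t)\le\phi(\cdot-x')+\vartheta_1 .
\]
This forces $|x'-x(t)|\le C\vartheta_2$. Since $\psi>0$ and $\langle\phi',\psi\rangle=0$, we get $m\le C\vartheta_2^2$, a contradiction for small $\vartheta_2$. Thus $m\le C\vartheta_2$ throughout, and $\kappa de^{\lambda_0(\tau-1)/2}\le C$.
\end{proof}

\subsection{The limit of slow recovery}
We prove Proposition~\ref{prop:rigid}. The \emph{triangle} of speed $s$ and height $H$ with apex $(S,X)$ is the set $\{S-H\le S'\le S,\ |X'-X|\le s(S-S')\}$. Its \emph{base} is the side at time $S-H$. In case (b) the rules below are used in $\{S>0\}$. A triangle that crosses $\{S=0\}$ and avoids the origin is cut off at a small positive time, where its section lies in $\Omega_-$.

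\subsubsection{Local rules}
Each rule has a mirror image.

\step{(R0) Relaxation} By Chebyshev's inequality and a diagonal argument, there are sets of \emph{typical} times, with complements of vanishing slow measure on bounded intervals, that have the following property. Let $U$ be a locally uniform limit of $u_n(t_n+\cdot,x_n+\cdot)$, with $t_n$ typical and $(\eps_nt_n,\eps_nx_n)\to z$. Then
\[
f(U)-\uv(z)\le\partial_tU-\partial_x^2U\le f(U)-\lv(z)\qquad\text{on }\R^2,
\]
and $U\le u_L$ if $z\in\Omega_-$. Compare $U$ with spatially constant solutions started in the distant past. It follows that $U$ lies between the smallest root of $f=\uv(z)$ and the largest root of $f=\lv(z)$. If $z\in\Omega_-$ and $\lv(z)>v_-$, then also $U\le h_-(\lv(z))$.

Along a vertical segment in $\Omega_-$ on which $\lv>v_-$, equation \eqref{fhn2} therefore gives
\[
\partial_S\uv\le h_-(\lv)-\gamma\uv,\qquad\partial_S\lv\ge h_-(\uv)-\gamma\lv .
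\]
By Gr\"onwall's inequality, if $\lv=\uv$ initially, then they stay equal and solve $\partial_SV=h_-(V)-\gamma V$.

\step{(R1) Spreading} \emph{Let $\mu\in[v_-,v_b/2)$. Suppose that a segment from $z'\in\cl\Omega_+$ to a later point $z$ has speed less than $c(\mu)$, and that $\uv<\mu$ on it. Then $z\in\Omega_+$.}

Take a short horizontal interval in $\Omega_+$ near $z'$, at a typical time. By (R0) it is a valid base for the mirror image of Lemma~\ref{lem:bar}(a), with an expanding trapezoid. There is no restriction on the action, since $E_{v_b-\mu}=\infty$. By Lemma~\ref{lem:y}(b) the interior of the trapezoid lies in $\Omega_+$. Repeat this along short pieces of the segment.

The same lemma gives $R_0,\delta_0>0$, uniform in $\mu\in[v_-,v_b/4]$, with the following property. Suppose that $\uv(z)<\mu$ and that, along a subsequence, $w_n\ge h_+(\mu)-\delta_0$ on horizontal intervals of fast length $2R_0$ that converge to $z$. Then $z\in\cl\Omega_+$. We call such intervals \emph{seeds}.

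\step{(R2) Persistence} \emph{Let $\Delta$ be a triangle of speed $s>\max\{c(\mu),0\}$ on which $\lv>\mu>v_-$. In case (a) assume $|\mu|\le\eta_1$. If the base lies in $\Omega_-$, then so does the apex.}

This follows from (R0) and Lemmas~\ref{lem:y} and~\ref{lem:bar}(a), applied to a slightly larger trapezoid. The proof also shows that the exceptional fast times near the apex have measure at most $C\|g_n\|^2$, with the norm taken over that trapezoid.

\step{(R3) Dichotomy} \emph{There are $\lambda,\eta_0>0$ with the following property. Let $\mu_0\in[v_-,0]$, with $\mu_0=0$ in case (a). Let $\Delta$ be a triangle of speed $c(\mu_0)-\lambda$ on which $\mu_0-\eta_0<\lv\le\uv<\mu_0+\eta_0$. Suppose that $\lv>v_-$ on $\Delta\setminus\cl\Omega_+$ and that the base lies in $\Omega_-$. Then the apex lies in $\Omega_-\cup\cl\Omega_+$.}

We first choose the constants. There are $\theta,t_*,\eta_0>0$ such that the following holds for all $\mu_0\in[v_-,0]$. Let $w$ be bounded by the common bound of the sequence and solve \eqref{weq} on $[t-t_*,t]\times[x-t_*,x+t_*]$. Let $|v-\mu_0|$, the error term, and $\|g\|_{L^2}$ be at most $\eta_0$ there. If $w(t,x)\ge h_+(\mu_0)-2\theta$, then $w(t,\cdot)\ge h_+(\mu_0)-\delta_0$ on $[x-R_0,x+R_0]$.

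Indeed, otherwise a limit would be a bounded ancient solution of $\partial_tU=\partial_x^2U+f(U)-\mu_0$ that attains the value $h_+(\mu_0)$ at the final time without being constant. But $U\le h_+(\mu_0)$ by comparison, so this contradicts the strong maximum principle.

Put $\lambda=\min\{\lambda_\theta,c_0\}/2$. Decrease $\eta_0\le\min\{\eta_1,v_b/4\}$ until $c$ varies by less than $\lambda$, and $h_+$ by less than $\theta$, over distances $\eta_0$ in $[v_-,v_b/4]$.

Now suppose that the apex is not in $\cl\Omega_+$. By (R1), $\Delta$ does not meet $\cl\Omega_+$. So a neighborhood of $\Delta$ contains no seeds for large $n$. Choose $\mu$ with $\max\{v_-,\mu_0-\eta_0\}<\mu<\min_\Delta\lv$. By the choice of $\theta$, we have $w_n\le h_+(\mu)-\theta$ near $\Delta$ at every time $t$ with $\|g_n\one_{[t-t_*,t]}\|\le\eta_0$. The remaining times have bounded measure. Since $c(\mu_0)-\lambda\ge c(\mu)-\lambda_\theta$, Lemma~\ref{lem:bar}(b) shows that the apex lies in $\Omega_-$.

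\subsubsection{Fronts and backs}
\begin{lemma}\label{lem:liouville}
Let $\eta$ be smaller than a constant that depends only on $a$, $\gamma$ and the bound on $(u_n,v_n)$. Suppose that on $\{S<S_0\}$ the limit is $\eta$-close to a pattern $(\tilde T,\tilde B)$. In case (a) this may be an $\eta$-drifting pattern, and in case (b) it is the pattern asserted in Proposition~\ref{prop:rigid}(b). Suppose also that
\begin{equation}\label{K}
\uv<v_+\qquad\text{on }\{S<S_0\}\setminus\cl\Omega_- .
\end{equation}
Then on $\{S<S_0\}$ the limit equals a pattern of the same type.
\end{lemma}

In case (a), condition \eqref{K} is automatic, since $\uv\le v_b+\eta$.

\begin{proof}
All sets are understood within $\{S<S_0\}$.

\step{Step 1: the front is sharp} Let $|S-\tilde T(X)|\le\eta$. Consider the triangle with apex $(S,X)$, speed $c_0-\lambda$ and height $10\eta/\lambda$. Since $\tilde T$ has slope at most $(1+\eta)/c_0$, its base lies in $\{S<\tilde T-\eta\}$. On the triangle $\lv$ and $\uv$ are $O(\eta)$. By (R3) the apex lies in $\Omega_-\cup\cl\Omega_+$. For a birth pattern the triangle may contain the origin, but then the apex lies in $\cl\Omega_+$ by (R1).

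Let $T(X)$ be the first time $S\ge\tilde T(X)-\eta$ with $(S,X)\in\cl\Omega_+$, truncated at $S_0$. By (R1), $T$ is Lipschitz and $\{T<S<\tilde B-\eta\}\subset\Omega_+$. By the dichotomy, $\{S<T\}\subset\Omega_-$.

\step{Step 2: the front is straight} We claim that $\lv=\uv=0$ for $S\le T$. In case (b) this follows from (R0). In case (a), take a vertical segment of slow length $H$ below the front. Apply Lemma~\ref{lem:damp} in a thin slow strip around it, with $|\cB|=o(1/\eps_n)$. This bounds $\lv^2$ and $\uv^2$ at the top by $Ce^{-\gamma H}$. Let $H\to\infty$. For the rest type the proof is now complete.

By semicontinuity, $\lv$ and $\uv$ are arbitrarily small near any point of the front. So (R1) gives $|T'|\le1/c_0$. Next let $T(X)<S_0$, and exclude the birth point. The point $(T(X),X)$ is not in $\Omega_-$. By (R2), for every $s>c_0$ and all small $H$ there is $X'$ with
\[
|X'-X|\le sH,\qquad T(X')\le T(X)-H .
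\]
Hence $|T'|=1/c_0$ almost everywhere on $\{T<S_0\}$, and $T$ has no local minimum there except at the birth point. On an interval, a function without local minima first increases and then decreases. Since $T$ is within $\eta$ of $\min\{\tilde T,S_0\}$, it agrees below $S_0$ with the front of a pattern of the same type. Let $B_0$ be the back of that pattern and $D_0$ its duration $B_0-T$. Then $|B_0-\tilde B|\le\eta$ wherever the back is relevant.

\step{Step 3: the back is sharp} Let $|S-B_0(X)|\le2\eta$ and put $\mu_0=V_+(D_0(X))\in[v_b,v_+]$. By \eqref{Deq}, the slope of $B_0$ within distance $O(\eta/\lambda)$ of $X$ is at most $1/(|c(\mu_0)|-\lambda/2)$ for small $\eta$. So the triangle with apex $(S,X)$, speed $|c(\mu_0)|-\lambda$ and height $10\eta/\lambda$ has its base in $\Omega_+$. The mirror image of (R3) applies, thanks to \eqref{K}.

As in Step~1 we obtain a Lipschitz function $B$, truncated at $S_0$ and within $2\eta$ of $\min\{B_0,S_0\}$, with
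\[
\{T<S<B\}\subset\Omega_+,\qquad\{S>B\}\subset\Omega_- .
\]
By (R0) and \eqref{K}, $\lv=\uv=V_+(S-T)$ for $T\le S\le B$, and $B-T\le S_+$.

\step{Step 4: $B\le B_0$} By the mirror image of (R1), $|B'|\le1/|c(V_+(B-T))|$ almost everywhere on $\{B<S_0\}$. Follow a straight piece of the front in its direction of travel. Where $B>B_0$, the difference $B-B_0$ is strictly decreasing, at a rate that is bounded below when $B-B_0$ is. For a birth pattern we have $B\le B_0$ at $X=0$, hence everywhere. For the other types a positive value of $B-B_0$ would grow without bound in the backward direction, which contradicts Step~3.

\step{Step 5: $B\ge\min\{B_0,S_0\}$} Suppose that $B(X_1)<S_0$ and $d=B_0(X_1)-B(X_1)>0$. Let
\[
\Sigma=\{X:\ B(X)\le B(X_1),\ B(X)-B_0(X)\le-d\}.
\]
There is $\kappa=\kappa(d)>0$ such that $|c(V_+(B-T))|\le(1-2\kappa)\,|c(V_+(D_0))|$ on $\Sigma$. The function $\Phi=B-B_0-\frac\kappa2B$ attains its minimum on $\Sigma$. Indeed, $\Sigma$ is compact for a birth pattern, and otherwise $B\to-\infty$ at its infinite ends.

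Let $X$ be a minimizer. The point $(B(X),X)$ is not in $\Omega_+$. Apply the mirror image of (R2) there, with a speed slightly above $|c(V_+(B(X)-T(X)))|$ and a small height $H$. It yields $X'$ with
\[
B(X')\le B(X)-H,\qquad B_0(X')\ge B_0(X)-(1-\kappa)H .
\]
Then $X'\in\Sigma$ and $\Phi(X')<\Phi(X)$, a contradiction.

So the back is $B_0$. Above it, (R0) gives $\lv=\uv=V$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
The limit equals a pattern on some half-plane $\{S<S_1\}$. In case (a) this is Lemma~\ref{lem:liouville}, and in case (b) it holds with $S_1=0$. It suffices to show that any such $S_1$ can be increased.

Take $\eta$ small and $\rho\ll\eta$. Up to time $S_1+\rho$, the functions $\lv$ and $\uv$ are within $C\rho$ of $V$. Consider a point with $S_1\le S<S_1+\rho$ at vertical distance more than $\eta$ from the front and the back. The triangle of speed $1$ and height $2\rho$ with this apex lies in one phase of the pattern, and its base lies in $\{S<S_1\}$. By (R2) or its mirror image, the apex belongs to the correct set $\Omega_\pm$. Hence the limit is $\eta$-close to the pattern on $\{S<S_1+\rho\}$.

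Lemma~\ref{lem:liouville} now extends the equality, once \eqref{K} is checked. Among all patterns, $V$ takes the value $v_+$ only at the point $z_+=(S_+,0)$ of the birth pattern. So \eqref{K} is clear for small $\rho$, except for a birth pattern with $S_1=S_+$. We treat this case, in which the action is zero and $\lv=\uv=v_+$ at $z_+$.

\step{The back starts at $z_+$} We show that $z_+\in\cl\Omega_-$. Any limit $U$ of translates of $u_n$ centered at points tending to $z_+$ solves $\partial_tU=\partial_x^2U+f(U)-v_+$, with $h_-(v_+)\le U\le u_R$. Thus $Y=u_R-U$ solves
\[
\partial_tY=\partial_x^2Y+Y^2(k-Y),\qquad0\le Y\le k=u_R-h_-(v_+).
\]
We use the hair-trigger theorem of Aronson and Weinberger \cite[Theorem~3.1]{AW}. In one dimension it applies to a nonlinearity that is positive on $(0,k)$, vanishes at both ends, and is at least $\kappa Y^3$ near zero. It states that every nonzero solution with values in $[0,k]$ tends to $k$ locally uniformly.

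If some $U$ differs from $u_R$, we therefore obtain mirror seeds that converge to $z_+$, and $z_+\in\cl\Omega_-$. Otherwise $u_n-\gamma v_n\ge\kappa$ near $z_+$ for large $n$, since $u_R>\gamma v_+$. Then $\lv>v_+$ just above $z_+$. There the equation $f=\lv$ has a single root, which is less than $u_L$. By (R0) these points lie in $\Omega_-$, and again $z_+\in\cl\Omega_-$.

\step{Verification of \eqref{K}} Choose $s$ with $c_0<s<|c(v_+)|$. By the mirror image of (R1), the cone $|X|<s(S-S_+)$ lies in $\Omega_-$ near $z_+$. Put $m=u_R-\gamma v_+=V_+'(S_+)>0$. As we approach $z_+$, rule (R0) gives $\partial_S\uv\le m+o(1)$, while
\[
\uv(S_+,X)=v_+-(m+o(1))|X|/c_0 .
\]
Outside the cone, for $S\ge S_+$ and small $X\ne0$, it follows that
\[
\uv\le v_+-(m+o(1))\,|X|\Big(\frac1{c_0}-\frac1s\Big)<v_+ .
\]
Away from $z_+$ the bound holds for small $\rho$, by the Lipschitz continuity in $S$. This proves \eqref{K}, and hence (a) and (b).

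For (c), cover $K$ by finitely many neighborhoods of apexes of small triangles and use the remark after (R2). For the rest pattern apply Lemma~\ref{lem:bar}(a) with $\mu=-\eta_1$, $s=1$ and $\vartheta=u_L/8$, on one trapezoid in $[-5,5]^2$ that contains $[0,1]^2$ in its interior. Then $u_n>u_L/2$ forces $\|y\|_\infty>u_L/8$, and Lemma~\ref{lem:y}(b) gives the bound.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AHM} M.~Alfaro, D.~Hilhorst, and H.~Matano. The singular limit of the Allen-Cahn equation and the FitzHugh-Nagumo system. \emph{J. Differential Equations}, 245:505--565, 2008.
\bibitem{AW} D.~G. Aronson and H.~F. Weinberger. Multidimensional nonlinear diffusion arising in population genetics. \emph{Adv. Math.}, 30:33--76, 1978.
\bibitem{AGG} R.~Arratia, L.~Goldstein, and L.~Gordon. Two moments suffice for Poisson approximations: the Chen-Stein method. \emph{Ann. Probab.}, 17:9--25, 1989.
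\bibitem{BR} J.~Baik and E.~M. Rains. The asymptotics of monotone subsequences of involutions. \emph{Duke Math. J.}, 109:205--281, 2001.
\bibitem{BS} G.~Barles and P.~E. Souganidis. A new approach to front propagation problems: theory and applications. \emph{Arch. Rational Mech. Anal.}, 141:237--296, 1998.
\bibitem{BBLT} C.~H. Bennett, M.~B\"uttiker, R.~Landauer, and H.~Thomas. Kinematics of the forced and overdamped sine-Gordon soliton gas. \emph{J. Stat. Phys.}, 24:419--442, 1981.
\bibitem{BG} P.~Bernuzzi and T.~Grafke. Large deviation minimisers for stochastic partial differential equations with degenerate noise. arXiv:2409.17839, 2024.
\bibitem{Borell} C.~Borell. The Brunn-Minkowski inequality in Gauss space. \emph{Invent. Math.}, 30:207--216, 1975.
\bibitem{CNW} Y.-Y. Chen, H.~Ninomiya, and C.-H. Wu. Global existence and uniqueness of solutions for one-dimensional reaction-interface systems. arXiv:2104.04971, 2021.
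\bibitem{DS} P.~Dehghanpour and R.~H. Schonmann. Metropolis dynamics relaxation via nucleation and growth. \emph{Comm. Math. Phys.}, 188:89--119, 1997.
\bibitem{DM} Y.~Du and H.~Matano. Convergence and sharp thresholds for propagation in nonlinear diffusion problems. \emph{J. Eur. Math. Soc.}, 12:279--312, 2010.
\bibitem{EGK} K.~Eichinger, M.~V. Gnann, and C.~Kuehn. Multiscale analysis for traveling-pulse solutions to the stochastic FitzHugh-Nagumo equations. \emph{Ann. Appl. Probab.}, 32:3229--3282, 2022. arXiv:2002.07234.
\bibitem{FJ} W.~G. Faris and G.~Jona-Lasinio. Large fluctuations for a nonlinear heat equation with noise. \emph{J. Phys. A}, 15:3025--3055, 1982.
\bibitem{FP} P.~L. Ferrari and M.~Pr\"ahofer. One-dimensional stochastic growth and Gaussian ensembles of random matrices. arXiv:math-ph/0505038, 2005.
\bibitem{FM} P.~C. Fife and J.~B. McLeod. The approach of solutions of nonlinear diffusion equations to travelling front solutions. \emph{Arch. Rational Mech. Anal.}, 65:335--361, 1977.
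\bibitem{HH} C.~H.~S. Hamster and H.~J. Hupkes. Stability of traveling waves on exponentially long timescales in stochastic reaction-diffusion equations. \emph{SIAM J. Appl. Dyn. Syst.}, 19:2469--2499, 2020.
\bibitem{Hastings} S.~P. Hastings. On the existence of homoclinic and periodic orbits for the FitzHugh-Nagumo equations. \emph{Quart. J. Math. Oxford}, 27:123--134, 1976.
\bibitem{Henry} D.~Henry. \emph{Geometric Theory of Semilinear Parabolic Equations}. Lecture Notes in Math. 840, Springer, 1981.
\bibitem{HL} H.~Henry and H.~Levine. Wave nucleation rate in excitable systems in the low noise limit. arXiv:cond-mat/0301094, 2003.
\bibitem{Jones} C.~K. R.~T. Jones. Stability of the travelling wave solution of the FitzHugh-Nagumo system. \emph{Trans. Amer. Math. Soc.}, 286:431--469, 1984.
\bibitem{JKL} C.~K. R.~T. Jones, N.~Kopell, and R.~Langer. Construction of the FitzHugh-Nagumo pulse using differential forms. In \emph{Patterns and Dynamics in Reactive Media}, Springer, 1991.
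\bibitem{KrS} J.~Krug and H.~Spohn. Anomalous fluctuations in the driven and damped sine-Gordon chain. \emph{Europhys. Lett.}, 8:219--224, 1989.
\bibitem{KS} J.~Kr\"uger and W.~Stannat. A multiscale-analysis of stochastic bistable reaction-diffusion equations. \emph{Nonlinear Anal.}, 162:197--223, 2017.
\bibitem{KSS} M.~Krupa, B.~Sandstede, and P.~Szmolyan. Fast and slow waves in the FitzHugh-Nagumo equation. \emph{J. Differential Equations}, 133:49--97, 1997.
\bibitem{KvW} C.~Kuehn and J.~van Winden. Synchronization by noise for traveling pulses. arXiv:2501.13565, 2025.
\bibitem{Mac} J.~MacLaurin. Phase reduction of waves, patterns, and oscillations subject to spatially extended noise. \emph{SIAM J. Appl. Math.}, 83:1215--1244, 2023.
\bibitem{PS} M.~Pr\"ahofer and H.~Spohn. Universal distributions for growth processes in $1+1$ dimensions and random matrices. \emph{Phys. Rev. Lett.}, 84:4882--4885, 2000.
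\bibitem{TK} J.~J. Tyson and J.~P. Keener. Singular perturbation theory of traveling waves in excitable media. \emph{Phys. D}, 32:327--361, 1988.
\bibitem{vW} J.~van Winden. Noncommutative orbital stability of stochastic patterns in Banach spaces. arXiv:2406.16642, 2024.
\end{thebibliography}

\end{document}
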